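\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Yh}{\widehat{Y}}
\newcommand{\Ec}{{\mathcal E}}
\newcommand{\Oc}{{\mathcal O}}
\DeclareMathOperator{\eu}{eu}

\begin{document}

\title{On commensurability of generalized Baumslag--Solitar groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the finitely generated generalized Baumslag--Solitar groups up to abstract commensurability, and give an algorithm which decides whether two of them are commensurable. The criterion reduces to finitely many systems of linear equations.

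As part of the proof we show that the failure of slide--equivalence between JSJ decompositions found by Forester disappears in finite cyclic covers.
\end{abstract}

\maketitle

\section*{Introduction}

This paper solves the commensurability problem for generalized Baumslag--Solitar (GBS) groups, the fundamental groups of finite graphs of infinite cyclic groups. We give a necessary and sufficient condition for two such groups to have isomorphic subgroups of finite index (Theorem \ref{classification}), and an algorithm which tests it (Theorem \ref{algorithm}).

The difficulty of comparing these groups goes back to \cite{F:jsj}. There Forester showed that their defining graphs of groups are usually JSJ decompositions, and that two decompositions of one group need not be related by slide moves, contrary to a suggestion of Rips and Sela \cite{RS}. A group may have infinitely many reduced decompositions. For commensurability one must contend with this in every subgroup of finite index.

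Our criterion is stated in terms of the set $M$ of conjugacy classes of non-trivial elliptic subgroups. A positive integer $k$ acts on $M$ by passing to the subgroup of index $k$. Each class $m$ has a weight $\chi(m)$, the number of vertex groups in the class minus the number of edge groups, and a second weight $\tau(m)\in\{0,1\}$. After a computable passage to finite index subgroups, two non-elementary GBS groups are commensurable exactly when they are \emph{coupled}. This means that there are functions $d,d'\colon M\times M'\to\Z_{\geq0}$, with the same non-empty support and compatible with the action of the integers, such that
\[
\chi(m)\,d(m,m')=\chi(m')\,d'(m,m'),\qquad
\tau(m)\,d(m,m')=\tau(m')\,d'(m,m').
\]

Several cases were known. Farb and Mosher \cite{FM} showed that solvable Baumslag--Solitar groups are commensurable if and only if they are quasi-isometric. Whyte \cite{Wh} proved that every GBS group which is neither solvable nor virtually $F_n\times\Z$ is quasi-isometric to $BS(2,3)$, while the groups $BS(p,q)$ with $1<p<q$ coprime are pairwise incommensurable. Levitt \cite[Theorem 1.5]{Le} solved the commensurability problem for graphs which are strongly slide--free and have no proper plateau; in this case it reduces to Leighton's theorem on common finite covers \cite{Lei}. Casals-Ruiz, Kazachkov and Zakharov \cite{CKZ} classified the groups $BS(m,n)$ up to commensurability, and recorded the general classification as open. Later Forester \cite{F:lattices} introduced a commensurability invariant, the depth profile, to distinguish lattices in Baumslag--Solitar complexes.

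We use Levitt's theory of plateaus, and also the description of conjugacy and quasi-conjugacy classes due to Ascari, Casals-Ruiz and Kazachkov \cite{ACK}. The pair $(M,\chi)$ is a form of their ``linear invariants''. They found further, more delicate invariants, and showed that the linear ones do not determine the group. We prove that $(M,\chi)$ does determine the group up to finite cyclic covers. This is why the algorithm never has to decide whether two groups are isomorphic. The other main step turns a coupling into a pair of finite covers with the same $(M,\chi)$. Building covers from solutions of linear equations is familiar from work on Leighton's theorem, for instance \cite{Wo}, but here the two graphs need not have a common cover at all.

Section \ref{prelimsec} recalls moves and plateaus, and Section \ref{classsec} introduces the weights and couplings. The two main steps are Theorem \ref{cyclic} in Section \ref{slidesec} and Theorem \ref{realize} in Section \ref{coversec}. The classification and the algorithm are in Section \ref{commsec}.

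\section{Preliminaries}\label{prelimsec}

Graphs are as in \cite{Se}: an oriented edge $e$ runs from $\partial_0e$ to $\partial_1e$ and has reverse $\overline e$. A \emph{cell} is a vertex or an unoriented edge, and edges are always counted without orientation. The Euler characteristic of a finite graph $B$ is written $\eu(B)$. We write $\N$ for the \emph{multiplicative} monoid of positive integers.

\begin{definition}
A \emph{labelled graph} is a finite graph $\Gamma$ with a label $\lambda(e)\in\N$ for each oriented edge. It defines a graph of infinite cyclic groups, with vertex generators $a_v$, stable letters $t_e=t_{\overline e}^{-1}$, and relations
\[
t_e\,a_{\partial_1e}^{\lambda(\overline e)}\,t_e^{-1}=a_{\partial_0e}^{\lambda(e)}.
\]
If $\Gamma$ is connected, the fundamental group is denoted by $G(\Gamma)$. A \emph{covering} of labelled graphs is a covering map of constant finite degree which preserves labels. If $\Theta\to\Gamma$ is a connected covering then $G(\Theta)$ has finite index in $G(\Gamma)$.

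General GBS groups are obtained by allowing negative labels. The \emph{modular homomorphism} to $\Q^\times$ multiplies the ratios $\lambda(e)/\lambda(\overline e)$ around a loop. If its values are positive, then all labels can be made positive by changing generators of vertex and edge groups.

A GBS group is \emph{elementary} if it is $\Z$, $\Z^2$ or the Klein bottle group. Equivalently, its Bass--Serre tree has an invariant point or line \cite[Lemma 2.6]{F:jsj}. A subgroup of finite index has the same minimal subtree, so it is elementary if and only if the whole group is.
\end{definition}

\begin{definition}
Let $e$ be an edge with $\lambda(e)=1$ which is not a loop. A \emph{collapse move} deletes $e$ and $\partial_0e$, and reattaches every other edge $f$ with $\partial_0f=\partial_0e$ at $\partial_1e$, with label $\lambda(f)\lambda(\overline e)$. Its inverse is an \emph{expansion}, and a finite sequence of collapses and expansions is an \emph{elementary deformation}.

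Now let $e$ be any edge, and let $f\neq e,\overline e$ satisfy $\partial_0f=\partial_0e$ and $\lambda(f)=k\lambda(e)$. A \emph{slide move} reattaches this end of $f$ at $\partial_1e$, with label $k\lambda(\overline e)$. None of these moves changes the group of a component.
\end{definition}

The first part of the next theorem follows from \cite[Theorem 1.1]{F:trees} and \cite[Lemma 2.5]{F:jsj}; see also \cite{F:split}. The second is \cite[Theorem 3.3]{F:split}.

\begin{theorem}[Forester]\label{forester}
Let $\Gamma$ and $\Gamma'$ be connected labelled graphs.
\begin{enumerate}
\item If $G(\Gamma)$ and $G(\Gamma')$ are isomorphic and non-elementary, then $\Gamma$ and $\Gamma'$ are related by an elementary deformation.
\item There is an elementary deformation from $\Gamma$ to a labelled graph in which no vertex group is conjugate into the group of another vertex.
\end{enumerate}
\end{theorem}

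\begin{definition}
Let $p$ be a prime. A \emph{$p$--plateau} is a non-empty connected subgraph $P\subseteq\Gamma$ such that an edge $e$ with $\partial_0e\in P$ belongs to $P$ if and only if $p\nmid\lambda(e)$. We call a connected labelled graph \emph{plateau--free} if it has no $p$--plateau other than itself, for any $p$.
\end{definition}

The following is due to Levitt \cite[Corollary 6.6 and Proposition 6.8]{Le}. We include a proof because we need it to be effective.

\begin{proposition}\label{plateau}
\leavevmode
\begin{enumerate}
\item If $\Gamma$ is plateau--free, then every finite index subgroup of $G(\Gamma)$ is isomorphic to $G(\Theta)$ for a connected covering $\Theta\to\Gamma$.
\item Given a GBS group $G$, one can compute a plateau--free labelled graph whose group has finite index in $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G$ have Bass--Serre tree $X$, and label $\Gamma=G\backslash X$ by the indices of edge groups in vertex groups. For a normal subgroup $H$ of finite index and a cell $c$ of $\Gamma$, put $n_c=[G_c:H\cap G_c]$. If $v=\partial_0e$ and $g_e=\gcd(n_v,\lambda(e))$, then $n_e=n_v/g_e$, and every edge of $H\backslash X$ above $e$ has label $\lambda(e)/g_e$.

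For (a), suppose that a prime $p$ divides some $g_e$. The cells $c$ for which $n_c$ contains the largest power of $p$ form a subgraph. Its components are $p$--plateaus which do not contain $e$, a contradiction. So every $g_e$ is $1$, and for each vertex $x$ of $X$ the groups $H\cap G_x$ and $G_x$ have the same orbits on the edges at $x$. Hence $K\backslash X\to\Gamma$ is a covering of labelled graphs for every $K\supseteq H$. Every $K$ of finite index contains such an $H$.

For (b), consider those $H$ on which the modular homomorphism is positive. Suppose that $H\backslash X$ has a proper $p$--plateau $P$. Define a homomorphism from $H$ to the affine group of $\Z/p$ as follows. Send $a_v$ to $x\mapsto x+1$ for $v\in P$, send $t_e$ to multiplication by $\lambda(e)/\lambda(\overline e)$ for $e\in P$, and send all other letters to the identity. Some edge starting in $P$ has label divisible by $p$. So if we replace $H$ by the normal core in $G$ of the kernel, one of the finitely many integers $\lambda(e)/g_e$ decreases and none increases. Therefore $H\backslash X$ is plateau--free for some $H$. One finds it by listing the homomorphisms from $G$ onto finite groups and computing $H\backslash X$ for each kernel.
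\end{proof}

\section{Classes and weights}\label{classsec}

Up to Lemma \ref{local}, this section largely recasts material from \cite[\S2]{ACK} in the form we need.

\begin{definition}
For a labelled graph $\Gamma$, let $Y(\Gamma)$ be the graph with cells $(c,k)$, where $c$ is a cell of $\Gamma$ and $k\in\N$. The edge $(e,k)$ runs from $(\partial_0e,k\lambda(e))$ to $(\partial_1e,k\lambda(\overline e))$. The monoid $\N$ acts by multiplication in the second coordinate, and hence acts on the set $M=M(\Gamma)$ of components.

Elements $m\in M$ are called \emph{classes}. We write $Y_m$ for the component $m$ regarded as a graph, and $[c]$ for the class containing $(c,1)$. Thus $M$ is the $\N$--set with generators $[v]$ and relations $\lambda(e)[\partial_0e]=\lambda(\overline e)[\partial_1e]$. The class $k[v]$ represents the conjugacy class of $\langle a_v^k\rangle$.

In any $\N$--set, write $m_1\leq m_2$ if $m_2\in\N m_1$, and $m_1<m_2$ if also $m_2\not\leq m_1$. The equivalence classes of this preorder are the \emph{quasi-classes}, and they are partially ordered. An element is \emph{minimal} if its quasi-class is. The \emph{weights} of $m\in M$ are
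\begin{align*}
\chi(m)&=\#\{\text{vertices }v:[v]=m\}-\#\{\text{edges }e:[e]=m\},\\
\tau(m)&=\begin{cases}1&\text{if $Y_m$ is a tree, and either $m$ is minimal or $\chi(m)\neq0$,}\\0&\text{otherwise.}\end{cases}
\end{align*}
We call $\Gamma$ \emph{grounded} if $[v]$ is minimal for every vertex $v$.
\end{definition}

\begin{lemma}\label{invariance}
An elementary deformation induces an isomorphism of the $\N$--sets of classes which preserves $\chi$ and $\tau$. Every connected labelled graph can be deformed to a grounded one.
\end{lemma}

\begin{proof}
If $e$ is collapsed, then the edges $(e,k)$ form disjoint stars in $Y(\Gamma)$, and the new graph $Y$ is obtained by contracting them. This is an equivariant homotopy equivalence. The two deleted cells $e$ and $\partial_0e$ have the same class, so the weights are unchanged.

Now take $\Gamma$ as in Theorem \ref{forester}(b), and let $m\leq[v]$. Some vertex $w$ has $[w]\leq m$. Then $G_v$ is conjugate into $G_w$, so $w=v$ and $[v]\leq m$.
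\end{proof}

For an element $m$ of an $\N$--set put $S(m)=\{k\in\N:km\leq m\}$.

\begin{lemma}\label{quasi}
\leavevmode
\begin{enumerate}
\item $S(m)$ is a monoid generated by primes, and $m_1\leq m_2$ implies $S(m_1)\subseteq S(m_2)$. In particular it takes a constant value $S$ on each quasi-class $Q$.
\item $S$ acts on $Q$ by bijections, and the group $A\subseteq\Q_{>0}$ generated by $S$ acts transitively on $Q$. The stabilizer $\Lambda_Q\subseteq A$ of a point is non-trivial if $A$ is.
\item If $S(m_1)=S(m_2)=S$ and $sm_1=sm_2$ with $s\in S$, then $m_1=m_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $S(m)$ consists of the divisors of the integers which fix $m$, and an integer fixing $m$ fixes all of $\N m$. This gives (a) and (b). In (c) the two elements lie in one quasi-class, on which $s$ is injective.
\end{proof}

\begin{definition}
Let $S$ be generated by primes and let $A$ be the group it generates. Define $S^{-1}Y(\Gamma)$ in the same way as $Y(\Gamma)$, but with $k\in A\N$. The group $A$ acts freely on this graph, and every finite subgraph is carried into $Y(\Gamma)$ by an element of $S$. So its set of components is the set of fractions $S^{-1}M$. By Lemma \ref{quasi}(c), the classes $m$ with $S(m)=S$ embed in $S^{-1}M$, and we identify them with their images.

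For $m$ in a quasi-class $Q$ with monoid $S$, let $\Yh_m$ be the component of $S^{-1}Y(\Gamma)$ containing $Y_m$. Put
\[
Y_Q=\bigsqcup_{m\in Q}\Yh_m,\qquad \Gamma_Q=Y_Q/A.
\]
The graph $\Gamma_Q$ is connected, and forgetting the second coordinate immerses it in $\Gamma$. The map $\Yh_m\to\Gamma_Q$ is a regular covering with group $\Lambda_Q$. (Compare the graph of families in \cite{ACK}.)
\end{definition}

\begin{lemma}\label{local}
Let $m\in Q$.
\begin{enumerate}
\item A cell $c$ of $\Gamma$ is the first coordinate of a cell $(c,k)$ of $Y_Q$ if and only if $[c]\leq m$. If $[c]\in Q$, the possible values of $k$ are the elements of $A$.
\item The graph $\Gamma_Q$ is finite. Given a vertex of $Y_m$, one can compute $S$, $\Gamma_Q$ and $\Lambda_Q$.
\item $Y_m$ is a tree if and only if $\Yh_m$ is. This happens exactly when $\eu(\Gamma_Q)=1$, or $\eu(\Gamma_Q)=0$ and $A\neq1$.
\item One can decide whether a given class lies in $Q$, and if so write it as $am$ with $a\in A$. Equality of classes, minimality and the weights are computable.
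\end{enumerate}
\end{lemma}

\begin{proof}
The cell $(c,k)$ lies in $Y_Q$ if and only if $sk\in\N$ and $sk[c]\in Q$ for some $s\in S$. This gives (a).

For (b) we search in the manner of Karp and Miller \cite{KM}. Suppose we know a submonoid $S_0\subseteq S$ generated by primes, with group $A_0$; initially $S_0=1$. Explore the component of $m$ in the locally finite graph $S_0^{-1}Y(\Gamma)/A_0$. Its vertices are the pairs $(w,k)$, with $k\in\N$ prime to $S_0$, such that $s_1k[w]=s_2m$ for some $s_1,s_2\in S_0$. Only finitely many primes occur in these $k$, and only the exponents of primes dividing labels can vary.

If the component is infinite, then by Dickson's lemma we meet two vertices $(w,k)$ and $(w,jk)$ with $j>1$. From $s_1k[w]=s_2m$ and $s_3jk[w]=s_4m$ we get $jm\leq js_2s_3m=s_1s_4m\leq m$. So $j\in S$. We add its prime factors to $S_0$ and start again, which can happen only finitely often. Eventually the component is finite. Any $j$ fixing $m$ then lies in $S_0$, since $(w,k)\in Y_m$ implies $(w,j^nk)\in Y_m$ for all $n$. Hence $S_0=S$, and we have found $\Gamma_Q$. The group $\Lambda_Q$ is computed by lifting generators of $\pi_1(\Gamma_Q)$.

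Every finite connected subgraph of $\Yh_m$ is carried into $Y_m$ by an element of $S$, so one of these graphs is a tree if and only if the other is. This happens when the surjection $\pi_1(\Gamma_Q)\to\Lambda_Q$ is injective. As $\Lambda_Q$ is free abelian and is trivial only when $A$ is, (c) follows.

A class $m_1$ lies in $Q$ if and only if $S(m_1)=S$ and a vertex of $Y_{m_1}$ maps into $\Gamma_Q$. Lifting a path in $\Gamma_Q$ then gives $a$, and $m_1=m$ if and only if $a\in\Lambda_Q$. By (a), $m$ is minimal if and only if $[w]\in Q$ for every vertex $(w,k)$ of $\Gamma_Q$. With (c), this proves (d).
\end{proof}

Call a map $\pi\colon L\to M$ of $\N$--sets \emph{proper} if its fibres are finite and non-empty, and $k\,\pi^{-1}(m)=\pi^{-1}(km)$ for all $k$ and $m$.

\begin{lemma}\label{proper}
If $\pi$ is proper then $S(l)=S(\pi l)$ for all $l\in L$. Consequently $\pi$ maps each quasi-class onto a quasi-class and preserves strict inequalities, and every $m<\pi l$ is the image of some $l_1<l$. In particular $l$ is minimal if and only if $\pi l$ is.
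\end{lemma}

\begin{proof}
An integer fixing $l$ fixes $\pi l$. An integer fixing $\pi l$ permutes its finite fibre, so some power of it fixes $l$. Thus $S(l)=S(\pi l)$. The rest follows because $l<kl$ if and only if $k\notin S(l)$.
\end{proof}

A covering $\Theta\to\Gamma$ induces a covering $Y(\Theta)\to Y(\Gamma)$ and a map $\pi\colon M(\Theta)\to M(\Gamma)$. Let $\deg(l)$ be the degree of $Y_l\to Y_{\pi l}$.

\begin{lemma}\label{cover}
The map $m\mapsto\sum_{\pi l=m}\deg(l)\,l$ is $\N$--equivariant, and $\pi$ is proper. Moreover $\chi(l)=\deg(l)\chi(\pi l)$ and $\tau(l)=\deg(l)\tau(\pi l)$.
\end{lemma}

\begin{proof}
For any vertex $y$ of $Y_m$, the given sum is the sum of the classes of the lifts of $y$. This proves equivariance, and hence properness. The cells of $Y_l$ with second coordinate $1$ are the lifts of those of $Y_{\pi l}$, which gives the formula for $\chi$. Finally, a connected finite cover of a graph is a tree if and only if the base is, and the degree is then $1$.
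\end{proof}

In particular, a covering of a grounded graph is grounded.

\begin{definition}\label{coupling}
Let $\Gamma$ and $\Gamma'$ be connected labelled graphs, with sets of classes $M$ and $M'$. A \emph{coupling} is a pair of functions $d,d'\colon M\times M'\to\Z_{\geq0}$ such that:
\begin{enumerate}
\item the formal sums
\[
d(m)=\sum_{m'}d(m,m')\,m',\qquad d'(m')=\sum_m d'(m,m')\,m
\]
are finite, and $d(km)=k\,d(m)$ and $d'(km')=k\,d'(m')$, where $k\in\N$ acts on the classes in each sum;
\item $d$ and $d'$ have the same non-empty support $J$;
\item $\omega(m)\,d(m,m')=\omega(m')\,d'(m,m')$ for $\omega\in\{\chi,\tau\}$ and all $(m,m')$.
\end{enumerate}
If a coupling exists we say that $\Gamma$ and $\Gamma'$ are \emph{coupled}.
\end{definition}

By (a) we have $d(km,km')\geq d(m,m')$, and likewise for $d'$. So $J$ is an $\N$--set, and $d,d'$ are constant on its quasi-classes. The sum of the coefficients of $d(m)$ does not depend on $m$, because $\Gamma$ is connected. It follows that the projection $J\to M$ is proper, and similarly so is $J\to M'$.

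\begin{lemma}\label{equivalence}
Being coupled is an equivalence relation. A connected labelled graph is coupled to each of its connected coverings, and to each graph obtained from it by an elementary deformation.
\end{lemma}

\begin{proof}
Couplings compose by matrix multiplication: put
\[
d(m,m'')=\sum_{m'}d_1(m,m')\,d_2(m',m''),
\]
and likewise for $d'$. For a covering, let $d(l,\pi l)=1$ and $d'(l,\pi l)=\deg(l)$, with all other values zero, and use Lemma \ref{cover}. For a deformation use Lemma \ref{invariance}.
\end{proof}

\section{Slide moves in cyclic covers}\label{slidesec}

An end of an edge $f$, attached at $v$ with label $k$, can be slid along any path in $Y(\Gamma)$ starting at $(v,k)$, provided that the path does not use $f$ itself. In this section we remove that proviso by passing to a cover.

Let $\Omega(k)$ be the number of prime factors of $k$, counted with multiplicity. Define the cyclic covering $\Gamma[n]\to\Gamma$ to have cells $c_i$, for $c$ a cell of $\Gamma$ and $i\in\Z/n$, with
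\[
\partial_0(e_i)=(\partial_0e)_{i-\Omega(\lambda(e))},\qquad
\partial_1(e_i)=(\partial_1e)_{i-\Omega(\lambda(\overline e))}.
\]
We say that $e_i$ lies in \emph{layer} $i$. If $\Gamma$ is connected then all components of $\Gamma[n]$ are isomorphic.

\begin{theorem}\label{cyclic}
Let $\Gamma$ and $\Gamma'$ be connected labelled graphs, and let $\phi\colon M(\Gamma)\to M(\Gamma')$ be an isomorphism of $\N$--sets preserving $\chi$. Then for all sufficiently large $n$, the components of $\Gamma[n]$ and $\Gamma'[n]$ have isomorphic groups. If $\phi$ is induced by a bijection of vertex sets, then $\Gamma[n]$ and $\Gamma'[n]$ are related by slide moves for all sufficiently large $n$.
\end{theorem}

\begin{proof}
For each vertex $v'$ of $\Gamma'$ write $\phi^{-1}[v']=k[v]$. Add $v'$ to $\Gamma$ as a leaf, joined to $v$ by an edge labelled $1$ at $v'$ and $k$ at $v$. Enlarge $\Gamma'$ symmetrically. These are expansions, and they lift to expansions of the cyclic covers. So it is enough to prove the second statement.

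We may thus assume that the graphs have the same vertex set $V$, that $Y(\Gamma)$ and $Y(\Gamma')$ define the same connectivity relation $\sim$ on $V\times\N$, and that $\Gamma$ and $\Gamma'$ have equally many edges of each class. Let $\approx$ be the equivalence relation generated by the pairs $(px,py)$ with $p$ prime and $x\sim y$.

For $0\leq j\leq\infty$ let $Y^j$ be the graph on $V\times\N$ whose edges are
\[
(e',k)\in Y(\Gamma')\ \text{ with }1\leq\Omega(k)\leq j,\qquad
(e,k)\in Y(\Gamma)\ \text{ with }\Omega(k)>j.
\]
We claim that the connectivity relation of every $Y^j$ is $\approx$. This is clear for $j=0$ and $j=\infty$. Suppose it holds for $j$. Adding the edges $(e',1)$ to $Y^j$ has the same effect on components as adding them to $Y^\infty$, so it gives a graph with connectivity relation $\sim$. The edges of $Y^{j+1}$ are exactly the multiples by primes of the edges of this graph. The claim follows by induction.

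Next regard each edge $e$ of $\Gamma$ as the pair of endpoints of $(e,1)$. These pairs are the edges of a graph on the set of $\approx$--classes, whose components are the $\sim$--classes. The same is true for $\Gamma'$, with the same number of edges in each component. Any two finite connected unlabelled graphs with the same vertices and equally many edges are related by sliding edges over other edges, since each can be turned into a star on a chosen vertex with loops at its centre. Hence the family of pairs for $\Gamma$ can be changed into the family for $\Gamma'$ in finitely many steps. Each step replaces one entry $x$ of one pair by an element $y$, where either
\begin{itemize}
\item[(i)] $\{x,y\}$ is another member of the current family, or
\item[(ii)] $x\approx y$.
\end{itemize}
Fix such a sequence of steps.

There is a constant $C$ such that, for every $j$ and every step of type (ii), some path in $Y^j$ from $x$ to $y$ uses only edges with $\Omega(k)\leq C$. Indeed, choose paths in $Y^\infty$. They lie in $Y^j$ for all large $j$, and the claim provides paths for the finitely many remaining values of $j$.

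Let $n>C$. For $0\leq j\leq n$ let $\Theta_j$ be the labelled graph on $V\times\Z/n$ which has the edges of $\Gamma'[n]$ in layers $0,\dots,j-1$ and those of $\Gamma[n]$ in layers $j,\dots,n-1$. We slide $\Theta_j$ to $\Theta_{j+1}$ by carrying out our sequence of steps in layer $j$. Here an entry $(v,k)$ stands for an end attached at $v_{j-\Omega(k)}$ with label $k$.

A step of type (i) is a slide over another edge of layer $j$. For a step of type (ii), follow the chosen path in $Y^j$. Crossing an edge $(f,k)$ of this path is a slide over $f_{j-\Omega(k)}$. Since $1\leq\Omega(k)<n$, that edge is not in layer $j$, and it is present in $\Theta_j$ by the definition of $Y^j$. Thus $\Theta_0=\Gamma[n]$ and $\Theta_n=\Gamma'[n]$ are related by slide moves.
\end{proof}

A labelled graph with non-elementary group and all labels greater than $1$ is a JSJ decomposition in the sense of Rips and Sela \cite[Theorem 2.15 and Proposition 2.17]{F:jsj}. The slide--inequivalent examples of \cite{F:jsj}, with positive parameters, are of this kind.

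\begin{corollary}
Let $\Gamma$ and $\Gamma'$ define the same non-elementary group, and suppose that all their labels are greater than $1$. Then the labelled graphs $\Gamma[n]$ and $\Gamma'[n]$ are related by slide moves for all large $n$.
\end{corollary}

\begin{proof}
Theorem \ref{forester} and Lemma \ref{invariance} provide $\phi$. The vertices $(v,1)$ are isolated in $Y(\Gamma)$. So the classes $[v]$ are distinct, and they are exactly the classes not of the form $km$ with $k>1$. The same holds for $\Gamma'$, and therefore $\phi$ is induced by a bijection of vertex sets.
\end{proof}

\section{Covers with the same weights}\label{coversec}

This section is occupied by the proof of the following result.

\begin{theorem}\label{realize}
Let $\Gamma$ and $\Gamma'$ be connected, grounded and coupled. Then there are connected coverings $\Theta\to\Gamma$ and $\Theta'\to\Gamma'$, and an isomorphism of $\N$--sets $M(\Theta)\to M(\Theta')$ preserving $\chi$.
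\end{theorem}

The coverings are built by working upwards through the quasi-classes. At each stage either there is enough freedom to make both covers as connected as possible, or the graphs involved are so simple that only a colouring problem remains. The next two lemmas serve these two cases.

\begin{lemma}\label{monodromy}
Let an abelian group $A$ act freely on a graph $Y$, with finite connected quotient $B$. Let $F$ be a set of edges such that $B-F$ is connected. Suppose that $|F|=2$, or that $|F|=1$ and $A=1$. Then every covering of $B-F$ of degree $d\geq3$ extends to a covering of $B$ whose pullback to each component of $Y$ is connected.
\end{lemma}

\begin{proof}
Choose a maximal tree in $B-F$. The free generators of $\pi_1(B)$ corresponding to $F$ can be given arbitrary monodromy. If $|F|=1$, use a $d$--cycle. If $|F|=2$, use generators of the symmetric group. The fundamental group of a component of $Y$ contains the commutator subgroup of $\pi_1(B)$, so its monodromy contains the alternating group, which is transitive.
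\end{proof}

\begin{lemma}\label{colour}
Let $K$ be a finite bipartite graph, possibly with multiple edges, with valence $d$ on one side and $d'$ on the other. Let $r(z),r'(z)$ be positive integers indexed by a finite set of colours $z$, with $\sum r(z)=d$ and $r(z)/r'(z)=d/d'$. Then the edges can be coloured so that each colour $z$ occurs $r(z)$ times at every vertex of the first side and $r'(z)$ times at every vertex of the second.
\end{lemma}

\begin{proof}
Write $(d,d')=h(b,b')$ with $b,b'$ coprime. Then $(r(z),r'(z))=h_z(b,b')$ for integers $h_z$ with sum $h$. Split each vertex into $b$ or $b'$ vertices of valence $h$. By K\H{o}nig's theorem, the resulting regular bipartite graph is a disjoint union of $h$ perfect matchings. Give colour $z$ to $h_z$ of them.
\end{proof}

\begin{definition}
Let $\Gamma$ be grounded. A quasi-class $Q$ is \emph{essential} if it contains the class of a cell. Equivalently, $Q$ is minimal or $\chi$ is not identically zero on $Q$. The \emph{level} of an essential $Q$ is the greatest length $i$ of a chain $Q_0<\dots<Q_i=Q$ of essential quasi-classes. So level $0$ means minimal. The cells whose classes have level at most $i$ form a subgraph $\Gamma^i$ containing all the vertices. If $Q$ has level $i$, then by Lemma \ref{local}(a) every cell $(c,k)$ of $Y_Q$ has either $[c]\in Q$ or $c\in\Gamma^{i-1}$.

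Suppose that $i>0$, and let $B$ be a finite connected cover of $\Gamma_Q$. An edge of $B$ is \emph{new} if it lies over an edge $e$ of $\Gamma$ with $[e]\in Q$. Let $B^-$ be obtained by deleting the new edges. Let $t(B)$ be the number of components of $B^-$ which are trees, let $u(B)$ be the number of other components, and put
\[
\sigma(B)=\#\{\text{new edges}\}-t(B).
\]
Contracting each component of $B^-$ gives a connected graph with first Betti number
\begin{equation}\label{betti}
\sigma(B)-u(B)+1\geq0.
\end{equation}
Passing to a cover of degree $D$ multiplies $t$ and $\sigma$ by $D$, and multiplies $u$ by at most $D$.
\end{definition}

\begin{lemma}\label{prepare}
After replacing a connected grounded graph $\Gamma$ by a connected covering, we may assume that $\sigma(B)>0$ implies $\sigma(B)>u(B)$, for all $Q$ and $B$ as above.
\end{lemma}

\begin{proof}
It is enough to arrange this for $B=\Gamma_Q$. For each component $Z$ of $\Gamma_Q^-$ which is not a tree, the infinite group $\pi_1(Z)$ embeds in the free group $\pi_1(\Gamma)$. There are finitely many pairs $(Q,Z)$. By residual finiteness there is a connected regular covering $\Theta\to\Gamma$ such that each $\pi_1(Z)$ has image of order greater than $u(\Gamma_Q)$ in the deck group.

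Let $R$ be a non-minimal essential quasi-class of $\Theta$, lying over $Q$. By Lemma \ref{proper}, $\Theta_R$ is a component of the pullback of $\Theta$ to $\Gamma_Q$, and its new edges are the lifts of the new edges. Let $D$ be its degree and let $u=u(\Gamma_Q)$. If $\sigma(\Theta_R)>0$ then
\[
u(\Theta_R)\leq\frac{uD}{u+1}<D\leq D\sigma(\Gamma_Q)=\sigma(\Theta_R).\qedhere
\]
\end{proof}

By Lemma \ref{equivalence} we may assume, for the rest of this section, that both $\Gamma$ and $\Gamma'$ satisfy Lemma \ref{prepare}. Fix a coupling with support $J$, and multiply it by $3$ so that its non-zero values are at least $3$. Primed symbols refer to $\Gamma'$.

A quasi-class $O$ of $J$ projects onto quasi-classes $Q$ and $Q'$, and all three have the same $S$ and $A$. By Lemma \ref{proper} and Definition \ref{coupling}(c), $Q$ is essential if and only if $Q'$ is. Their levels then agree, because descending chains can be lifted to $J$ and projected to the other side. We call this the level of $O$. There are finitely many $O$ of each level.

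Whenever such an $O$ is fixed, we write $d,d'$ for the constant values of the coupling on $O$. For $o=(m,m')\in O$ let $\Yh_o$ be a copy of $\Yh_m$, and put
\[
Y_O=\bigsqcup_{o\in O}\Yh_o,\qquad B=Y_O/A,
\]
where $a\in A$ carries $\Yh_o$ to $\Yh_{ao}$. Then $B$ is a finite connected cover of $\Gamma_Q$. If $[c]\in Q$, the cells of $B$ over $c$ correspond to the classes $m'$ with $([c],m')\in O$. Define $Y'_O$ and $B'$ symmetrically. Summing the equations for $\chi$ over $O$ gives
\begin{equation}\label{count}
\begin{aligned}
d\cdot\eu(B)&=d'\cdot\eu(B')&&\text{at level }0,\\
d\cdot\#\{\text{new edges of }B\}&=d'\cdot\#\{\text{new edges of }B'\}&&\text{at higher levels.}
\end{aligned}
\end{equation}
Also $O$ contains a pair whose entries are minimal or have $\chi\neq0$. The equation for $\tau$ at this pair shows that
\begin{equation}\label{trees}
d=d'\quad\text{if the components of $Y_O$ and $Y'_O$ are trees.}
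\end{equation}

\begin{definition}
A \emph{realization of level $i$} consists of coverings $\Theta\to\Gamma^i$ and $\Theta'\to\Gamma'^{\,i}$, and an identification of $M(\Theta)$ and $M(\Theta')$ with a single $\N$--set $L$ under which the two functions $\chi$ agree. We require the following of the induced maps $\pi\colon L\to M$ and $\pi'\colon L\to M'$.
\begin{itemize}
\item[(R1)] For each vertex $v$ of $\Gamma$, the sum of $\pi'[\tilde v]$ over the lifts $\tilde v$ of $v$ is $d([v])$. The symmetric statement holds for $\Gamma'$.
\item[(R2)] If $o=(\pi l,\pi'l)$ is minimal, then $\deg(l)/\deg'(l)=d(o)/d'(o)$.
\end{itemize}
By equivariance, (R1) implies that each vertex of $Y_m$ has exactly $d(m,m')$ lifts to $Y(\Theta)$ whose class is sent to $m'$ by $\pi'$. In particular $(\pi,\pi')$ maps $L$ onto $J$.
\end{definition}

\begin{lemma}\label{base}
There is a realization of level $0$.
\end{lemma}

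\begin{proof}
By Lemma \ref{local}(a), $\Gamma^0$ is the disjoint union of the graphs $\Gamma_Q$ with $Q$ minimal, and the labels of $\Gamma_Q$ lie in its monoid $S$. For each $O$ of level $0$ we will choose a covering $\Theta_O\to B$ of degree $d$, and let $\Theta$ be the disjoint union of these.

Let $W\to Y_O$ be the pullback of $\Theta_O$. This is the part of $S^{-1}Y(\Theta_O)$ with second coordinate in $A$. By Lemmas \ref{proper} and \ref{quasi}, $\pi_0(W)$ is the set of classes of $\Theta_O$ lying over $Q$. Since the labels lie in $S$,
\[
M(\Theta_O)=\pi_0(W)\times\{k\in\N:k\text{ is prime to }S\}.
\]
So it suffices to arrange an isomorphism $\pi_0(W)\cong\pi_0(W')$ of $A$--sets over $O$, such that corresponding components have degrees in the ratio $d:d'$. Conditions (R1) and (R2) then hold by construction, and $\chi$ is preserved by Lemma \ref{cover} and Definition \ref{coupling}(c).

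By \eqref{count}, $\eu(B)$ and $\eu(B')$ have the same sign. If they are negative, or if they vanish and $A=1$, use Lemma \ref{monodromy} on both sides. Then $\pi_0(W)=O=\pi_0(W')$, with degrees $d$ and $d'$. Otherwise the components of $Y_O$ and $Y'_O$ are trees by Lemma \ref{local}(c), and $d=d'$ by \eqref{trees}. Take trivial coverings. Both sets of components are then $O\times\{1,\dots,d\}$, and all degrees are $1$.
\end{proof}

Now suppose that we have a realization $(\Theta,\Theta',L)$ of level $i-1$, and fix $O$ of level $i$. Let
\[
T=\{x\in S^{-1}L:(\pi x,\pi'x)\in O\}.
\]
Let $W\subseteq S^{-1}Y(\Theta)$ and $W'\subseteq S^{-1}Y(\Theta')$ be the unions of the components belonging to $T$, and let $Y_O^-\subseteq Y_O$ be the preimage of $B^-$. Sending each component $x$ into $\Yh_{(\pi x,\pi'x)}$ defines an $A$--equivariant covering $W\to Y_O^-$.

This covering has constant degree $d$. Indeed, after translating by an element of $S$, any vertex of $Y_O$ lies in $Y_m\subseteq\Yh_{(m,m')}$ for some $(m,m')\in O$. By (R1), exactly $d$ of its lifts are sent to $m'$ by $\pi'$. The others are sent to different classes with the same monoid $S$, and these remain different from $m'$ in $S^{-1}M'$.

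An \emph{extension} of $W$ is an $A$--equivariant covering $W^+\to Y_O$ which restricts to $W$ over $Y_O^-$. Equivalently, it is an extension of the covering $W/A\to B^-$ over the new edges.

\begin{lemma}\label{extend}
There are extensions $W^+$ and $W'^+$ such that the surjections $T\to\pi_0(W^+)$ and $T\to\pi_0(W'^+)$ have the same fibres, and corresponding components have degrees in the ratio $d:d'$.
\end{lemma}

\begin{proof}
An $A$--orbit $U\subseteq T$ determines a component of $W/A$ and a component of $W'/A$. Counting cells, we find that both have Euler characteristic
\begin{equation}\label{euler}
\sum_{l\in L}\chi(l)\cdot\#\{k\in\N:k\text{ is prime to }S\text{ and }kl\in U\}.
\end{equation}
So one is a tree if and only if the other is. Let $T_0\subseteq T$ be the union of the orbits giving trees. These are the orbits lying over the tree components of $B^-$, and also those lying over the tree components of $B'^-$. Hence $d\,t(B)=d'\,t(B')$, and $u(B)=0$ if and only if $u(B')=0$. By \eqref{count}, $d\,\sigma(B)=d'\,\sigma(B')$. In view of \eqref{betti}, $B$ and $B'$ fall into the same one of the following cases.

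\smallskip
\emph{Case 1:} $\sigma>0$, or else $\sigma=u=0$ and $A=1$.

\emph{Case 2:} $u=0$, and either $\sigma=-1$, or $\sigma=0$ and $A\neq1$.

\emph{Case 3:} $u=1$ and $\sigma=0$.
\smallskip

In Case 1 the Betti number \eqref{betti} is at least $2$ by Lemma \ref{prepare}, or it is $1$ and $A=1$. So Lemma \ref{monodromy} applies with $F$ a set of new edges, after extending arbitrarily over the other new edges. We obtain $\pi_0(W^+)=O=\pi_0(W'^+)$, with degrees $d$ and $d'$, as required.

In the other two cases we first specify an $A$--set $R$ over $O$, which will become the set of components, together with $A$--invariant degrees $r,r'\colon R\to\N$. They will satisfy
\begin{equation}\label{ratio}
\sum_{z\text{ over }o}r(z)=d\quad(o\in O),\qquad \frac{r(z)}{r'(z)}=\frac d{d'}\quad(z\in R).
\end{equation}
In Case 2 we have $\eu(B)=-\sigma(B)$, and likewise for $B'$. So the components of $Y_O$ and $Y'_O$ are trees by Lemma \ref{local}(c), and $d=d'$ by \eqref{trees}. Take $R=O\times\{1,\dots,d\}$ and $r=r'=1$.

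In Case 3 let $Z$ be the component of $B^-$ which is not a tree. By \eqref{betti} its inclusion in $B$ is a homotopy equivalence, so its preimage $Z_o$ in $\Yh_o$ is connected. Take $R=T-T_0$. An element $z\in R$ over $o$ is a component of $W$ covering $Z_o$, and a component of $W'$ covering $Z'_o$. Let $r(z)$ and $r'(z)$ be the degrees. They sum to $d$ and $d'$ over $o$, so for \eqref{ratio} we must show that $r(z)/r'(z)$ does not depend on $z$.

The component of $W/A$ given by $z$ covers $Z$ with degree $r(z)[\Lambda_O:\Lambda_z]$, where $\Lambda_z$ is the stabilizer of $z$. The same index appears on the other side, so \eqref{euler} gives
\[
r(z)\eu(Z)=r'(z)\eu(Z').
\]
This settles the matter unless both Euler characteristics vanish. If they vanish and $A\neq1$, then $Z_o$ and $Z'_o$ are trees by Lemma \ref{local}(c), and $r(z)=r'(z)=1$.

Suppose that they vanish and $A=1$. Then $R\subseteq L$, and $Z$ is a finite component of $Y(\Gamma^{i-1})$ with exactly one cycle. Let $k$ be the largest second coordinate of a cell of $Z$. For each $z\in R$ this is the largest integer with $z\in kL$, so $Z'$ gives the same $k$. The cells with second coordinate $k$ form non-empty subgraphs $Z[k]$ and $Z'[k]$. The preimage of $Z[k]$ in $Y_z$ is the disjoint union of the graphs $kY_l$ with $kl=z$. Therefore
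\[
r(z)\eu(Z[k])=\sum_{kl=z}\chi(l)=r'(z)\eu(Z'[k]).
\]
Again we are done unless both sides vanish. In that event $Z[k]$ is connected and contains the cycle of $Z$, and likewise for $Z'[k]$. Their preimages in the component $z$ are then connected. So there is exactly one $l$ with $kl=z$, and it has $\deg(l)=r(z)$ and $\deg'(l)=r'(z)$. Choose vertices $(v,k)\in Z[k]$ and $(v',k)\in Z'[k]$. Then $l$ lies over the minimal pair $([v],[v'])$, which does not depend on $z$. Now (R2) completes the proof of \eqref{ratio}.

It remains, in Cases 2 and 3, to distribute the trees of $T_0$ among the elements of $R$ equivariantly. For a finite tree $x$ whose cells are pairs $(c,k)$, put
\[
\beta(x)=\prod_{\text{vertices }(v,k)}k\ \Big/\prod_{\text{edges }(e,k)}k\ \in\Q_{>0}.
\]
Since $\eu(x)=1$, we have $\beta(ax)=a\beta(x)$. Call $x$ \emph{centred} if no prime of $S$ occurs in $\beta(x)$. Every $x$ is then uniquely of the form $ax_0$ with $a\in A$ and $x_0$ centred. For $x\in T_0$, the number $\beta(x)$ is the product of $k^{\chi(l)}$ over the pairs $(k,l)\in A\N\times L$ with $kl=x$. So it is the same whether computed in $W$ or in $W'$. It also equals the value of $\beta$ on the image of $x$ in $Y_O$ or $Y'_O$, since $x$ maps isomorphically onto each image.

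For $o\in O$ define a finite bipartite graph $K_o$. The vertices on one side are the centred components of $Y_O^-\cap\Yh_o$ lying over tree components of $B^-$. The other side is defined in the same way from $B'$. The edges are the centred elements of $T_0$ over $o$, each joining its two images. The valences are $d$ and $d'$. Colour $K_o$ by the elements of $R$ over $o$, using Lemma \ref{colour} and \eqref{ratio}.

These colourings extend uniquely to an $A$--map $g\colon T_0\to R$ over $O$. In Case 3 extend $g$ to $T$ by the identity on $R$. Now for each $z\in R$ over $o$, every vertex of $\Yh_o$ has exactly $r(z)$ lifts to $W$ of colour $z$, and every vertex of $\Yh'_o$ has exactly $r'(z)$ such lifts to $W'$. For one edge in each $A$--orbit of edges of $Y_O-Y_O^-$, choose a colour--preserving bijection between the fibres over its endpoints, and translate by $A$. This defines $W^+$, and we define $W'^+$ in the same way.

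The part of $W^+$ with colour $z$ covers $\Yh_o$ with degree $r(z)$. It is connected: in Case 2 the degree is $1$, and in Case 3 its restriction over $Z_o$ is connected. The same holds for $W'^+$. Thus both maps from $T$ are identified with $g$, and the degrees have the right ratio by \eqref{ratio}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realize}]
We extend a realization $(\Theta,\Theta',L)$ of level $i-1$ to one of level $i$. Apply Lemma \ref{extend} to every $O$ of level $i$. Let $e$ be an edge of $\Gamma^i-\Gamma^{i-1}$ and let $o=([e],m')\in J$. Each lift to $W^+$ of the edge $(e,1)$ of $\Yh_o$ joins vertices $(\tilde v,\lambda(e))$ and $(\tilde w,\lambda(\overline e))$. For each such lift, add to $\Theta$ an edge from $\tilde v$ to $\tilde w$ lying over $e$. Every lift $\tilde v$ of $\partial_0e$ is used exactly once, namely for $m'=\pi'(\lambda(e)[\tilde v])$, and similarly at the other end. So the result is a covering $\Theta^+\to\Gamma^i$. Construct $\Theta'^+$ in the same way.

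The $\N$--set $M(\Theta^+)$ is the quotient of $L$ by one relation for each added edge. Each relation equates two elements lying over the same point of some $O$ of level $i$. In particular $\pi$ and $\pi'$ descend to the quotient, and $W^+$ is the part of $S^{-1}Y(\Theta^+)$ lying over $O$.

For $m\in Q$ the graph $Y_m$ is a component of $Y(\Gamma^i)$. So by Lemmas \ref{cover} and \ref{proper}, the classes of $\Theta^+$ over $Q$ have monoid $S$, and they embed in $S^{-1}M(\Theta^+)$. Hence two elements of $L$ over $O$ become equal in $M(\Theta^+)$ if and only if their images in $T$ lie in the same component of $W^+$. The same holds for $\Theta'^+$. By Lemma \ref{extend}, the defining relations of each quotient hold in the other, and so $M(\Theta^+)=M(\Theta'^+)$ as quotients of $L$.

The old cells contribute equally to the two functions $\chi$ on this quotient. The added edges contribute only at classes $l$ lying over a pair $(m,m')$ of level $i$, where they give $\deg(l)\chi(m)$ and $\deg'(l)\chi(m')$. By the preceding paragraph these degrees are those of the corresponding components of $W^+$ and $W'^+$. Their ratio is $d:d'$, so the contributions agree by Definition \ref{coupling}(c). Conditions (R1) and (R2) persist, since the vertices and the components over minimal classes are unchanged.

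Starting from Lemma \ref{base}, we reach after finitely many steps coverings of $\Gamma$ and $\Gamma'$ with the same $(L,\chi)$. The components of either covering correspond to the classes of the equivalence relation on $L$ generated by $l\sim kl$. Take a pair of corresponding components.
\end{proof}

\section{The commensurability problem}\label{commsec}

By Proposition \ref{plateau}(b), every GBS group is commensurable with the group of a plateau--free labelled graph. The elementary groups form two commensurability classes, those of $\Z$ and $\Z^2$. So the following theorem completes the classification.

\begin{theorem}\label{classification}
Let $\Gamma$ and $\Gamma'$ be plateau--free labelled graphs with non-elementary groups. Then $G(\Gamma)$ and $G(\Gamma')$ are commensurable if and only if $\Gamma$ and $\Gamma'$ are coupled.
\end{theorem}

\begin{proof}
If the groups are commensurable, then by Proposition \ref{plateau}(a) the graphs have connected coverings with isomorphic groups. These coverings are related by an elementary deformation, by Theorem \ref{forester}(a). So $\Gamma$ and $\Gamma'$ are coupled, by Lemma \ref{equivalence}.

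Conversely, suppose that they are coupled. By Lemma \ref{invariance} we may deform them to grounded graphs, which are still coupled. Theorem \ref{realize} gives connected coverings with the same $(M,\chi)$. By Theorem \ref{cyclic}, these have further connected coverings with isomorphic groups.
\end{proof}

\begin{theorem}\label{algorithm}
There is an algorithm which, given two finite connected graphs of infinite cyclic groups, decides whether their fundamental groups are commensurable.
\end{theorem}

\begin{proof}
After all possible collapses, the graph of an elementary group is a point, a loop with labels $\pm1$, or a segment with labels $\pm2$. So the elementary cases can be recognized and set aside. By Proposition \ref{plateau}(b) and Theorem \ref{classification}, it remains to decide whether two given labelled graphs are coupled. We may assume that they are grounded, by listing elementary deformations and testing each result with Lemma \ref{local}(d).

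Let $\Ec\subseteq M$ be the finite set of non-minimal classes of edges. These are exactly the non-minimal classes with $\chi\neq0$, and both weights vanish on all other non-minimal classes. Define $\Ec'$ similarly.

Consider minimal quasi-classes $Q\subseteq M$ and $Q'\subseteq M'$ with the same monoid $S$, such that $\Lambda_Q\cap\Lambda_{Q'}$ has finite index in both $\Lambda_Q$ and $\Lambda_{Q'}$. A \emph{candidate} is an $A$--orbit $O\subseteq Q\times Q'$ for such a pair. Put
\[
O(m)=\sum_{m':\,(m,m')\in O}m',\qquad O'(m')=\sum_{m:\,(m,m')\in O}m.
\]
These sums are finite. For oriented edges with $[e]\in\Ec$ and $[e']\in\Ec'$, let $O_e$ be the image of $O([\partial_0e])$ under the action of $\lambda(e)$, and let $O'_{e'}$ be the image of $O'([\partial_0e'])$ under the action of $\lambda(e')$. Call $O$ \emph{admissible} if every $O_e$ is supported in $\Ec'$ and every $O'_{e'}$ is supported in $\Ec$.

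We claim that a coupling exists if and only if there are a non-empty finite set $\Oc$ of admissible candidates and positive integers $x_O,x'_O$, for $O\in\Oc$, such that
\begin{gather}
\sum_O x_O\,O_e=\sum_O x_O\,O_{\overline e},\qquad
\sum_O x'_O\,O'_{e'}=\sum_O x'_O\,O'_{\overline{e'}},\label{lin1}\\
\omega([e])\sum_O x_O\,\langle O_e,[e']\rangle
=\omega([e'])\sum_O x'_O\,\langle O'_{e'},[e]\rangle,\label{lin2}\\
\omega(m)\,x_O=\omega(m')\,x'_O\qquad\text{whenever }(m,m')\in O\in\Oc.\label{lin3}
\end{gather}
Here $e,e'$ range over the edges just described and $\omega$ ranges over $\{\chi,\tau\}$. The unknowns multiply coefficients, and $\langle\,\cdot\,,m\rangle$ denotes the coefficient of $m$.

Given a coupling, let $\Oc$ be the set of minimal quasi-classes of $J$, and let $x_O,x'_O$ be the values of $d,d'$ on $O$. These quasi-classes are candidates because the projections of $J$ are proper. We have $d([e])=\sum x_OO_e$. By Definition \ref{coupling}(c) and Lemma \ref{proper} this sum is supported in $\Ec'$, and symmetrically for $d'$. Admissibility and the equations follow.

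Conversely, given a solution, put $d(m)=\sum x_OO(m)$ for minimal $m$. In particular this defines $d$ on the generators $[v]$. It respects the relation given by an edge of minimal class, since the labels of that edge lie in $S$. It respects the other relations by \eqref{lin1}. So it extends equivariantly to $M$. Define $d'$ symmetrically. Both functions have support $\bigcup_{O\in\Oc}\N O$. A pair in this support is minimal in one coordinate if and only if it is minimal in the other. By admissibility, its first coordinate lies in $\Ec$ if and only if its second lies in $\Ec'$. So Definition \ref{coupling}(c) reduces to \eqref{lin2} and \eqref{lin3}, and the claim is proved.

There may be infinitely many admissible candidates. However, $O$ enters the equations only through its \emph{signature}, by which we mean the pair $(Q,Q')$, the sums $O_e$ and $O'_{e'}$, and the set of values taken on $O$ by $(\chi(m),\tau(m),\chi(m'),\tau(m'))$. Two members of $\Oc$ with the same signature can be replaced by one of them, by adding their unknowns. The sums are supported in $\Ec'$ and $\Ec$, with coefficients bounded by the indices of $\Lambda_Q\cap\Lambda_{Q'}$. So all signatures belong to a computable finite list, and we need only decide which of them occur.

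Fix $q\in Q$ and $q'\in Q'$. The candidates in $Q\times Q'$ are the orbits $O^a=A\cdot(q,aq')$ with $a\in A$. For $b\in A$ we have
\[
O^a(bq)=\sum_h\,(abh)q',
\]
where $h$ runs over coset representatives for $\Lambda_Q/(\Lambda_Q\cap\Lambda_{Q'})$, and there is a similar formula on the other side. For any $k\in\N$ we have $S\subseteq S(kq')$ and $k(cq')=c(kq')$ for $c\in A$. So by Lemma \ref{local}, each set $\{c\in A:k(cq')=m'\}$ is empty or is a computable coset of a subgroup of $A$. The same is true for $q$. Also $\chi$ is finitely supported, and $\tau$ is constant on each minimal quasi-class.

Identify $A$ with $\Z^n$ by means of its primes. By the preceding paragraph, the statement that some $O^a$ is admissible and has a given signature is an explicit first order sentence about $(\Z,+)$. By Presburger's theorem its truth is decidable.

Finally, for each non-empty set of signatures which occur, \eqref{lin1}--\eqref{lin3} is a finite homogeneous linear system with integer coefficients. It has a solution in positive integers if and only if it has one in positive rationals, and this is decided by linear programming.
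\end{proof}

We end with two families in which the criterion takes a simple form. Let $R(g;p,q)$ be the rose with $g$ loops, each labelled $p$ and $q$. When $p$ and $q$ are coprime it is plateau--free, and its group has index $g$ in $BS(gp,gq)$; see \cite{CKZ}.

\begin{example}
Suppose that $\Gamma$ and $\Gamma'$ are as in Theorem \ref{classification} and have no label equal to $1$. Each vertex is then a minimal quasi-class on its own, with $\chi=\tau=1$. The candidates are the pairs of vertices $(v,v')$, and \eqref{lin3} says that $x=x'$. So the groups are commensurable if and only if some non-zero matrix $(x_{vv'})$, with non-negative entries and supported on admissible pairs, satisfies \eqref{lin1} and \eqref{lin2}.

For two roses $R(g;p,q)$ and $R(g';p',q')$ with coprime labels $1<p<q$ and $1<p'<q'$, there is one candidate. It is admissible exactly when $(p,q)=(p',q')$, and then \eqref{lin2} says that $g=g'$.
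\end{example}

\begin{example}
Suppose instead that the classes of all cells of $\Gamma$ lie in one quasi-class $Q$, and likewise for $\Gamma'$. Then $\Ec$ and $\Ec'$ are empty, and only \eqref{lin3} remains. If the first Betti number of $\Gamma$ is $1$, then $\chi=0$ and $\tau=1$ on $Q$. If it is greater, then $\tau=0$ and $\chi$ is not identically zero. So groups of these two kinds are never commensurable.

Two groups of the first kind are commensurable if and only if $S=S'$ and the subgroups $\Lambda_Q,\Lambda_{Q'}$ of $A$ meet in finite index. Two groups of the second kind are commensurable if and only if $S=S'$ and the functions $a\mapsto\chi(aq)$ and $a\mapsto\chi(aq')$ on $A$ agree up to a translation and a positive factor, where $q\in Q$ and $q'\in Q'$ are base points.

For $R(g;1,n)$ with $n>1$, this function is $1-g$ times the indicator function of the subgroup $\langle n\rangle$. Together with the previous example, this recovers the classification in \cite{CKZ} of the groups $BS(m,n)$ with $|m|\neq|n|$.
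\end{example}

\end{document}
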